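\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\title{Classification of singular solutions to the fractional Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every positive solution of the fractional Yamabe equation in $\R^N\setminus\{0\}$ with a nonremovable singularity is of Delaunay type. It is periodic in the Emden--Fowler variable, and a conserved Hamiltonian determines it up to scaling. For $N\ge2$ and $0<s<N/2$, the result holds whenever $s\le2$ or $N\le 2s+2$. As an application, for $0<s<1$ we show that a local solution is asymptotic, at an isolated singularity, to one of these solutions.
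\end{abstract}

\maketitle

\section{Introduction}

This paper concerns positive solutions of the fractional Yamabe equation
\begin{equation}\label{main}
\Ds u=u^p\quad\text{in }\R^N\setminus\{0\},
\end{equation}
where
\[
N\ge2,\qquad 0<s<\frac N2,\qquad p=\frac{N+2s}{N-2s},\qquad \sigma:=\frac{N-2s}{2}.
\]
A \emph{singular solution} is a positive function $u\in C(\R^N\setminus\{0\})$ that is unbounded near the origin and satisfies \eqref{main} in the integral form
\begin{equation}\label{integral}
u(x)=(-\Delta)^{-s}u^p(x)=c_{N,s}\int_{\R^N}\frac{u(y)^p}{|x-y|^{2\sigma}}\,dy,\qquad x\neq0.
\end{equation}
For $0<s<1$ every positive classical solution of \eqref{main} satisfies \eqref{integral}; see Lemma \ref{classical}.

Singular solutions are known to be radial. If $u(x)=|x|^{-\sigma}v(t)$ with $t=\log|x|$, then \eqref{integral} becomes
\begin{equation}\label{cyl}
v=G*v^p\quad\text{in }\R,\qquad G(t):=c_{N,s}\int_{\mathbb S^{N-1}}(2\cosh t-2\omega_1)^{-\sigma}\,d\omega .
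\end{equation}
The scalings $u\mapsto\lambda^\sigma u(\lambda\,\cdot)$ become translations in $t$. With $f=v^p$, the Hamiltonian
\begin{equation}\label{ham}
\cH(v):=\frac sN\,v(t)^{p+1}+\frac12\iint_{a<t<b}G(b-a)\big(f(a)f'(b)-f(b)f'(a)\big)\,da\,db
\end{equation}
does not depend on $t$. We denote by $v_0$ the positive constant solution of \eqref{cyl} and put $h_0:=\cH(v_0)=\frac sNv_0^{p+1}$. The first theorem describes all singular solutions.

\begin{theorem}\label{thm1}
Assume that
\begin{equation}\label{range}
s\le2\qquad\text{or}\qquad N\le 2s+2 .
\end{equation}
Then every singular solution has the form $u(x)=|x|^{-\sigma}v(\log|x|)$, where $v$ is periodic and $0<\cH(v)\le h_0$. For each $h\in(0,h_0]$ there is, up to scaling, exactly one singular solution with $\cH(v)=h$.

If $h=h_0$, then $v\equiv v_0$. If $h<h_0$, then $v$ has a minimal period $T>0$, and a translate of $v$ is even and satisfies $v'<0$ in $(0,T/2)$.
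\end{theorem}

Condition \eqref{range} includes the whole range $0<s<1$ in every dimension $N\ge2$, and it is no restriction if $N\le6$. The second theorem shows that these solutions model every isolated singularity. We write $L^1_s$ for the space of functions on $\R^N$ that are integrable against $(1+|x|)^{-N-2s}$.

\begin{theorem}\label{thm2}
Let $0<s<1$. Let $u\in L^1_s\cap C^2(B_1\setminus\{0\})$ be nonnegative, unbounded near the origin, and satisfy $\Ds u=u^p$ in $B_1\setminus\{0\}$. Then there are $\alpha>0$ and a singular solution $u_*$ of \eqref{main} such that
\[
u(x)=u_*(x)\big(1+O(|x|^\alpha)\big)\quad\text{as }x\to0 .
\]
\end{theorem}

Radial symmetry and the existence of periodic solutions were known. What is new in Theorem \ref{thm1} is that no other solutions exist and that each level of $\cH$ carries only one. We do not treat $2<s<N/2-1$, and we make no claim about the monotonicity of the period in $h$.

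\subsection*{The singular Yamabe problem}
A solution of \eqref{main} defines a conformal metric $u^{2/\sigma}|dx|^2$ with constant fractional $Q$-curvature on the twice punctured sphere. In the \emph{local} case $s=1$, equation \eqref{cyl} is the ODE $-v''+\sigma^2v=v^p$, and
\[
\cH(v)=\tfrac12(\sigma^2v^2-v'^2)-\tfrac1{p+1}v^{p+1}.
\]
The closed level curves of $\cH$ in the half-plane $\{v>0\}$ give the Fowler, or Delaunay, solutions. Caffarelli, Gidas and Spruck \cite{CGS} proved that these model all isolated singularities, and the asymptotics were refined in \cite{KMPS}. The classification was extended by ODE methods to $s=2$ by Frank and K\"onig \cite{FK}, and to $s=3$ by Andrade and Wei \cite{AW}.

In the \emph{nonlocal} case $0<s<1$, Caffarelli, Jin, Sire and Xiong \cite{CJSX} established the sharp blow-up rate, the radial symmetry of entire singular solutions and the asymptotic symmetry of local ones. For other orders see \cite{CLO2,JX}. DelaTorre and Gonz\'alez \cite{DG} studied the equation on the cylinder and found a conserved Hamiltonian for its extension problem. Periodic solutions were constructed variationally by DelaTorre, del Pino, Gonz\'alez and Wei \cite{DPGW}, and for all orders by Jin and Xiong \cite{JX}.

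These works leave open whether every singular solution is periodic. The difficulty is that the phase space of \eqref{cyl} is infinite dimensional, so one conserved quantity does not determine an orbit. The closest result that we know is due to Andrade, DelaTorre, do \'O, Ratzkin and Wei \cite{ADORW}, who obtain a classification for $s<1$ sufficiently close to $1$.

\subsection*{Monotone potentials and the phase plane}
Our starting point is an idea of Chan, Gonz\'alez, Huang, Mainini and Volzone \cite{CGHMV}. For a convex nonlinearity, the difference of two radially decreasing solutions solves a linear equation whose potential is radially decreasing. The monotonicity formula of Cabr\'e and Sire \cite{CS} and of Frank, Lenzmann and Silvestre \cite{FLS} therefore applies to it. In \cite{CGHMV} this shows that a bounded ground state is determined by its value at the origin.

A singular solution has no value at the origin. However, its Kelvin transform is decreasing too, so the argument is available at both ends of the cylinder. We turn it into two weighted estimates, and deduce that the difference of two solutions lies in a two-dimensional space which depends continuously on the solutions. This space replaces the phase plane. It carries a nondegenerate Wronskian, and it follows that a level set of $\cH$ is locally a single orbit. Compactness then gives periodicity.

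We use the monotonicity formula in an integrated form, on the Fourier side, where it also makes sense for $s>1$. In this form it is a frequency condition of the kind introduced by Popov \cite{Po}. Frequency conditions were used by Smith \cite{Sm} to obtain Poincar\'e--Bendixson theorems in higher dimensions. The symplectic pairing of Jacobi fields is familiar for $s=1$ from \cite{MPU}, and Wronskians for nonlocal equations on the cylinder appear in \cite{ACDFGW}.

\subsection*{Organization of the paper}
Section \ref{prel} collects the properties of the kernel, the a priori bounds and the Wronskian. Section \ref{linear} treats the linear equation. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{class} and \ref{local}. Appendix \ref{app} contains an inequality for the Gamma function, which is the only place where \eqref{range} is used directly.

\section{Preliminaries: the equation on the cylinder and a priori bounds}\label{prel}

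\subsection{The kernel}
The function $G$ is even, positive and integrable, and it is smooth and decreasing on $(0,\infty)$. In particular $tG'\in L^1(\R)$. The classical formula for the Riesz potential of a power reads
\begin{equation}\label{symbol}
\int_\R G(t)e^{-\lambda t}dt=\frac1{\Lambda(\lambda)}\quad(|\re\lambda|<\sigma),\qquad
\Lambda(\lambda):=4^s\,\frac{\Gamma(s+\frac{\sigma+\lambda}2)\,\Gamma(s+\frac{\sigma-\lambda}2)}{\Gamma(\frac{\sigma+\lambda}2)\,\Gamma(\frac{\sigma-\lambda}2)} .
\end{equation}
Thus $v_0^{p-1}=\Lambda(0)$. The product formula for $\Gamma$ gives
\begin{equation}\label{product}
\frac{\Lambda(0)}{\Lambda(i\xi)}=\prod_{j\ge0}\frac{1+\xi^2/(\sigma+2s+2j)^2}{1+\xi^2/(\sigma+2j)^2}.
\end{equation}
This function has negative derivative for $\xi>0$, and it tends to $0$ by the Riemann--Lebesgue lemma. Hence there is a unique $\xi_0>0$ with $\Lambda(i\xi_0)=p\Lambda(0)$.

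The function $x\mapsto\int_{\mathbb S^{N-1}}|x-\omega|^{-2\sigma}d\omega$ is smooth and radial near $0$. Therefore, for some $\kappa>0$,
\begin{equation}\label{split}
G(t)=\frac{\kappa}{2\sigma}e^{-\sigma|t|}+R(t),\qquad R\in L^1(\R),\quad R(t)=O(e^{-(\sigma+2)|t|})\ \text{ as }|t|\to\infty .
\end{equation}
We fix $\gamma:=\sigma+\min\{s,1\}$ and use the spaces
\[
Y=e^{\gamma|t|}L^2(\R),\qquad X=e^{\gamma|t|}H^1(\R),\qquad X_\pm=e^{\pm\gamma t}H^1(\R)\subset X,
\]
with their natural norms. Convolution with $R$ is bounded on $Y$, but convolution with $G$ is not defined there. This motivates the following definition.

\begin{definition}\label{defL}
For $w,f\in Y$ we write $\cL w=f$ if the function $y:=w-R*f$ satisfies $-y''+\sigma^2y=\kappa f$.
\end{definition}

This relation is linear and translation invariant. It holds whenever $f$ has polynomial growth and $w=G*f$.

\subsection{Known results and classical solutions}
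We shall use two published theorems.

\begin{theorem}[\cite{CLO1,Li}]\label{bubble}
Every positive solution $u\in L^{p+1}_{\rm loc}(\R^N)$ of \eqref{integral} is a multiple of $(\lambda^2+|x-x_0|^2)^{-\sigma}$, for some $\lambda>0$ and $x_0\in\R^N$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{CJSX}}]\label{cjsx}
Under the assumptions of Theorem \ref{thm2} there is $C>0$ such that, near the origin,
\[
C^{-1}|x|^{-\sigma}\le u(x)\le C|x|^{-\sigma},\qquad u(x)=\bar u(|x|)\big(1+O(|x|)\big),
\]
where $\bar u(r)$ is the average of $u$ over $\partial B_r$.
\end{theorem}

\begin{lemma}\label{classical}
Let $0<s<1$, and let $u\in L^1_s\cap C^2(B_1\setminus\{0\})$ be a nonnegative solution of $\Ds u=u^p$ in $B_1\setminus\{0\}$. Then the equation holds in $\mathcal D'(B_1)$. If $u$ is a classical solution in all of $\R^N\setminus\{0\}$, then it satisfies \eqref{integral}.
\end{lemma}

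\begin{proof}
By Theorem \ref{cjsx}, $u\le C|x|^{-\sigma}$ near $0$, so $u^p$ is locally integrable. The distribution $D=\Ds u-u^p$ in $B_1$ is supported at the origin. For $\varphi\in C_c^\infty(\R^N)$ we have $|\Ds[\varphi(\cdot/\eps)]|\le C\eps^N(\eps+|x|)^{-N-2s}$, and so $\langle D,\varphi(\cdot/\eps)\rangle=O(\eps^\sigma)$. Hence $D=0$.

In the entire case, the Riesz decomposition theorem \cite[Chapter I]{La} gives $u=(-\Delta)^{-s}u^p+c$ with a constant $c\ge0$. If $c>0$ the potential would be infinite, so $c=0$.
\end{proof}

\subsection{Monotonicity and compactness}
Let $\cM$ be the set of nonnegative, locally Lipschitz solutions of \eqref{cyl} such that
\begin{equation}\label{cone}
|v'|\le\sigma v .
\end{equation}
This set is invariant under translations and under $t\mapsto-t$, and each of its elements is either positive or identically zero. Condition \eqref{cone} says that $u=r^{-\sigma}v(\log r)$ is nonincreasing and that $r^{2\sigma}u$ is nondecreasing. The next result is a standard application of moving spheres, see \cite{CJSX,CLO2,Li}. We include a proof because we need both monotonicity properties.

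\begin{proposition}\label{spheres}
Every singular solution is radial, and the corresponding $v$ belongs to $\cM$.
\end{proposition}

\begin{proof}
Fix $x_0\ne0$. For $0<\rho<|x_0|$ let $u_\rho(x)=(\rho/|x-x_0|)^{2\sigma}u(x^\rho)$, where $x^\rho$ is the inversion of $x$ in $\partial B_\rho(x_0)$. In $\Sigma_\rho=\{|x-x_0|>\rho\}\setminus\{0\}$, a change of variables gives
\begin{equation}\label{reflect}
u(x)-u_\rho(x)=\int_{\Sigma_\rho}k_\rho(x,y)(u^p-u_\rho^p)(y)\,dy,\qquad 0<k_\rho(x,y)\le c_{N,s}|x-y|^{-2\sigma}.
\end{equation}
Call $\rho$ good if $u\ge u_\rho$ in $\Sigma_\rho$. Since $u_\rho\in L^{p+1}(\Sigma_\rho)$, we may estimate $(u_\rho-u)_+$ in this space by the Hardy--Littlewood--Sobolev and H\"older inequalities. We find that either $\rho$ is good or
\[
\int_{\Sigma_\rho\cap\{u_\rho>u\}}u_\rho^{p+1}=\int_{B_\rho(x_0)\cap\{u>u_\rho\}}u^{p+1}\ge c(N,s)>0 .
\]
Thus small radii are good. The set of good radii is clearly closed in $(0,|x_0|)$. If $\rho$ is good, then $u\not\equiv u_\rho$ because $u$ is unbounded near $0$, and \eqref{reflect} gives $u>u_\rho$ in $\Sigma_\rho$. By dominated convergence the last integral is then small for nearby radii, so these are good too. Hence every $\rho<|x_0|$ is good.

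Letting the spheres tend to a hyperplane, we obtain $u(x)\ge u(y)$ whenever $0<|x|<|y|$. So $u$ is radial and nonincreasing. Given $0<r_1<r_2$, choose $|x_0|=r_1r_2/(r_1+r_2)$ and $x=r_2x_0/|x_0|$, and let $\rho\uparrow|x_0|$. This gives $u(r_2)\ge(r_1/r_2)^{2\sigma}u(r_1)$.
\end{proof}

\begin{lemma}\label{compact}
The set $\cM$ is bounded in $W^{2,\infty}(\R)$ and compact in $C^1_{\rm loc}(\R)$. Every $v\in\cM\setminus\{0\}$ satisfies $|v'|<\sigma v$.
\end{lemma}

\begin{proof}
Let $v\in\cM\setminus\{0\}$. By \eqref{cone}, $v(t)\ge v(t)^p\int G(\tau)e^{-p\sigma|\tau|}d\tau$. Hence $v$, $v'$, $V:=pv^{p-1}$ and $V'$ are uniformly bounded. Write $G=G_1+G_2$ with $G_1\in C_c^\infty$ and $\|G_2\|_1\|V\|_\infty\le\frac12$. Since $v'=G*(Vv')$, the quantity $m=\|v'(\cdot+\eps)-v'\|_\infty$ satisfies $m\le C|\eps|+m/2$. This bounds $v''$, and compactness follows by dominated convergence.

Next write $u^p=\int_0^\infty\mathbf 1_{B_\rho}\,|(u^p)'(\rho)|\,d\rho$. By the divergence theorem, the Riesz potential of $\mathbf 1_{B_\rho}$ has negative radial derivative at every $r\ne0,\rho$. Fatou's lemma gives $u'<0$, that is, $v'<\sigma v$. The other inequality follows by reflection.
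\end{proof}

From now on, convergence in $\cM$ means convergence in $C^1_{\rm loc}$. It implies convergence in $X$.

\subsection{The Wronskian and the Hamiltonian}
Let $\cL w=f$ and $\cL\tilde w=\tilde f$, with $y,\tilde y$ as in Definition \ref{defL}. We set
\[
\Omega_t(w,\tilde w):=\frac{(y\tilde y'-y'\tilde y)(t)}{\kappa}+\iint_{a<t<b}R(b-a)\big(f(a)\tilde f(b)-f(b)\tilde f(a)\big)\,da\,db,\qquad\Omega:=\Omega_0 .
\]
The right-hand sides $f,\tilde f$ will always be clear from the context. For instance, if $v\in\cM$ we use $\cL v=v^p$ and $\cL v'=(v^p)'$. The form $\Omega_t$ is bilinear and antisymmetric, and $\Omega_t(w,\tilde w)=\Omega(w(\cdot+t),\tilde w(\cdot+t))$. Since $e^{\gamma|t|}R\in L^1$ and $y,y''\in Y$,
\begin{equation}\label{Obound}
|\Omega(w,\tilde w)|\le C(\|w\|_Y+\|f\|_Y)(\|\tilde w\|_Y+\|\tilde f\|_Y).
\end{equation}
The first term of $\Omega_t$ has derivative $f\tilde y-\tilde fy$. By Fubini's theorem, the second has derivative $f\,(R*\tilde f)-\tilde f\,(R*f)$. Thus
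\begin{equation}\label{green}
\frac d{dt}\Omega_t(w,\tilde w)=f\tilde w-\tilde fw .
\end{equation}

Suppose that $w=G*f$ and $\tilde w=G*\tilde f$ with $f,\tilde f$ bounded. Then $y=\frac\kappa{2\sigma}e^{-\sigma|\cdot|}*f$, and substitution shows that $\Omega_t$ equals the double integral alone, with $G$ in place of $R$. Consequently \eqref{ham} reads
\[
\cH(v)=\tfrac12\Omega_t(v,v')+\tfrac sNv(t)^{p+1}.
\]
For $v\in\cM$ this is independent of $t$, by \eqref{green} and the identity $\frac sN=\frac12-\frac1{p+1}$. By \eqref{ham}, $\cH$ is continuous on $\cM$.

\begin{lemma}\label{difference}
If $v_1,v_2\in\cM$, and $v_1(0),v_2(0)$ lie in a fixed compact subset of $(0,\infty)$, then
\begin{equation}\label{diff}
\cH(v_1)-\cH(v_2)=\tfrac12\Omega(v_1-v_2,v_1'+v_2')+O\big(|v_1(0)-v_2(0)|^3\big).
\end{equation}
The remainder vanishes when $v_1(0)=v_2(0)$.
\end{lemma}

\begin{proof}
Put $a_j=v_j(0)$. Differentiating $\Omega(v_1(\cdot+t),v_2(\cdot+t))$ at $t=0$ and using \eqref{green}, we get
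\[
\Omega(v_1',v_2)+\Omega(v_1,v_2')=a_1^pa_2-a_2^pa_1 .
\]
Expanding the bilinear term in \eqref{diff}, we find that the remainder equals
\[
\tfrac12(a_1-a_2)(a_1^p+a_2^p)-\int_{a_2}^{a_1}x^p\,dx .
\]
This is the error of the trapezoidal rule.
\end{proof}

\section{The linear equation with a monotone potential}\label{linear}

We assume \eqref{range} from now on. Fix a large constant $M$ and let
\[
\cA:=\{V\in C^1(\R):\ 0\le V\le M,\ |V'|\le2sV\},\qquad \cE(V):=\{w\in X:\ \cL w=Vw\}.
\]
The observation of \cite{CGHMV} takes the following form. Let $v_1,v_2$ be positive bounded $C^1$ functions that satisfy \eqref{cone}. Their convex combinations also satisfy \eqref{cone}, and $(p-1)\sigma=2s$. Hence, for $M$ large,
\begin{equation}\label{potential}
v_1^p-v_2^p=V(v_1-v_2),\qquad V:=p\int_0^1\big(\theta v_1+(1-\theta)v_2\big)^{p-1}d\theta\in\cA .
\end{equation}
In particular $v_1-v_2\in\cE(V)$ if $v_1,v_2\in\cM\setminus\{0\}$. By Lemma \ref{compact} we also have $v'\in\cE(pv^{p-1})$ for $v\in\cM\setminus\{0\}$.

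The main estimate rests on the following inequality, which is proved in Appendix \ref{app}:
\begin{equation}\label{popov}
\mu(\xi):=-\re\frac{s+i\xi}{\Lambda(\gamma+i\xi)}>0\qquad\text{for all }\xi\in\R .
\end{equation}

\begin{proposition}\label{solve}
For each $V\in\cA$ there are linear operators $S_V^\pm:X_\pm\to X_\pm$ and $S_V:X\to X$, bounded uniformly in $V$, each of which maps $g$ to a solution $\phi$ of $\cL\phi=V\phi+g$.
\end{proposition}

\begin{proof}
Let
\[
G_+(t):=R(t)-\frac\kappa\sigma\sinh(\sigma t)\mathbf 1_{\{t>0\}},\qquad K(t):=e^{-\gamma t}G_+(t).
\]
Then $K\in L^1(\R)$, and $\cL(G_+*f)=f$ for every $f\in X_+$. By \eqref{symbol}, \eqref{split} and analytic continuation, the Laplace transform of $R$ is $1/\Lambda(\lambda)-\kappa/(\sigma^2-\lambda^2)$ for $|\re\lambda|<\sigma+2$. So convolution with $K$ is the Fourier multiplier $1/\Lambda(\gamma+i\xi)$. We claim that
\begin{equation}\label{apriori}
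\|z\|_{H^1}\le C\,\|z-K*(Vz)\|_{H^1}\qquad\text{for all }z\in H^1(\R),\ V\in\cA .
\end{equation}

Put $f=Vz$ and $\zeta=z-K*f$, and note that $\|f\|_{H^1}\le C_0\|z\|_{H^1}$. The inequality $V'\le2sV$ and Plancherel's theorem give
\begin{equation}\label{monotonicity}
0\le\int\Big(sV-\frac{V'}2\Big)z^2\,dt=\int f\,(z'+sz)\,dt=\int f\,(\zeta'+s\zeta)\,dt-\int\mu\,|\hat f|^2\,d\xi .
\end{equation}
By the Riemann--Lebesgue lemma there is $L$ such that $|\Lambda(\gamma+i\xi)|\ge2C_0$ for $|\xi|\ge L$. On $[-L,L]$ the continuous function $\mu$ has a positive minimum. Treating low and high frequencies separately, we obtain
\[
\|z\|_{H^1}\le\|\zeta\|_{H^1}+\|K*f\|_{H^1}\le\|\zeta\|_{H^1}+C\|z\|_{H^1}^{1/2}\|\zeta\|_{H^1}^{1/2}+\tfrac12\|z\|_{H^1},
\]
and \eqref{apriori} follows.

Since $\theta V\in\cA$ for $0\le\theta\le1$, the method of continuity shows that $z\mapsto z-K*(Vz)$ is invertible on $H^1$. Equivalently, for $g\in X_+$ the equation $\phi=G_+*(V\phi+g)$ has a unique solution $\phi=:S_V^+g$ in $X_+$. The class $\cA$ is invariant under $t\mapsto-t$, so reflection gives $S_V^-$. Finally, take a smooth $\chi$ equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$, and set $S_Vg=S_V^+(\chi g)+S_V^-((1-\chi)g)$.
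\end{proof}

\begin{remark}
Let $s<1$, $z=e^{-\gamma t}w$ and $W(r)=r^{-\sigma}w(\log r)$. Then $z'+sz=r^{1-s}W'(r)$, and $V'\le 2sV$ means that the potential $r^{-2s}V(\log r)$ is nonincreasing. So \eqref{monotonicity} comes from testing the radial equation against $W'$, as in \cite{CS,FLS,CGHMV}.
\end{remark}

\begin{proposition}\label{plane}
Let $V\in\cA$.
\begin{enumerate}
\item[(i)] The space $\cE(V)$ has dimension two.
\item[(ii)] Let $V_k\in\cA$ converge to $V$ in $C^1_{\rm loc}$, and let $w_k\in\cE(V_k)$ with $\|w_k\|_X\to1$. Then, along a subsequence, $w_k\to w$ and $V_kw_k\to Vw$ in $X$, for some $w\in\cE(V)\setminus\{0\}$.
\item[(iii)] If $w,\tilde w\in\cE(V)$ are linearly independent, then $\Omega(w,\tilde w)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $\tilde V\in\cA$, the linear map
\begin{equation}\label{transport}
w\longmapsto w+S_{\tilde V}\big((\tilde V-V)w\big)
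\end{equation}
sends $\cE(V)$ into $\cE(\tilde V)$. It is injective if $\|\tilde V-V\|_{W^{1,\infty}}$ is smaller than a constant independent of $V$ and $\tilde V$. Exchanging the two potentials, we see that the dimensions are then equal. Finitely many steps along the segment from $V$ to $0$ lead to $\cE(0)=\operatorname{span}\{e^{\sigma t},e^{-\sigma t}\}$.

(ii) Let $w^1,w^2$ be a basis of $\cE(V)$. By dominated convergence, $(V_k-V)w^j\to0$ in $X$. So the images of $w^1,w^2$ in $\cE(V_k)$ under \eqref{transport} converge to $w^1,w^2$. By (i) they form a basis for large $k$, and the coordinates of $w_k$ in this basis are bounded. The claim follows.

(iii) Let $w\in\cE(V)\setminus\{0\}$ and choose $g\in C_c^\infty(\R)$ with $\int gw\neq0$. Put $\phi_\pm=S_V^\pm g$. Then $\phi_+-\phi_-\in\cE(V)$, and $\frac d{dt}\Omega_t(\phi_\pm,w)=gw$ by \eqref{green}.

Every $\psi\in X_\pm$ satisfies $\|\psi(\cdot+t)\|_Y\le Ce^{\pm\gamma t}$. Every $\psi\in Y$ satisfies $\|\psi(\cdot+t)\|_Y=o(e^{\gamma|t|})$ as $|t|\to\infty$, by dominated convergence. Hence \eqref{Obound} gives $\Omega_t(\phi_\pm,w)\to0$ as $t\to\mp\infty$, and so
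\[
\Omega(\phi_+-\phi_-,w)=\int_\R gw\neq0 .
\]
Thus $\Omega$ is a nonzero antisymmetric form on the plane $\cE(V)$.
\end{proof}

In particular, at the constant solution we have
\begin{equation}\label{center}
\cE(pv_0^{p-1})=\operatorname{span}\{\cos\xi_0t,\ \sin\xi_0t\}.
\end{equation}

\section{Periodicity and uniqueness: proof of Theorem \ref{thm1}}\label{class}

The \emph{orbit} of $v\in\cM$ is the set of its translates. We write $\cM_h=\{v\in\cM:\cH(v)=h\}$.

\subsection{Periodicity}

\begin{lemma}\label{rigid}
\begin{enumerate}
\item[(i)] Let $v_k,\tilde v_k\in\cM$ converge to the same nonconstant $v$, and let $\cH(v_k)=\cH(\tilde v_k)$. Then, for large $k$, $\tilde v_k=v_k(\cdot+\tau_k)$ with $\tau_k\to0$.
\item[(ii)] The constant $v_0$ is isolated in $\cM_{h_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $t_*$ with $v'(t_*)\ne0$. After translations that tend to $0$, we may assume that $v_k(t_*)=\tilde v_k(t_*)=v(t_*)$. Suppose that $d_k:=\|v_k-\tilde v_k\|_X\neq0$ along a subsequence, and note that $d_k\to0$. By \eqref{potential} and Proposition \ref{plane}(ii), we may assume that $(v_k-\tilde v_k)/d_k$ converges to some $w\in\cE(pv^{p-1})\setminus\{0\}$. Dividing \eqref{diff} by $d_k$ gives $\Omega(w,v')=0$. But $w(t_*)=0\ne v'(t_*)$, so $w$ and $v'$ are independent. This contradicts Proposition \ref{plane}(iii).

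(ii) Suppose that $v_k\to v_0$ in $\cM_{h_0}$ and that $d_k:=\|v_k-v_0\|_X\ne0$. Along a subsequence, $(v_k-v_0)/d_k\to w$ and $(v_k^p-v_0^p)/d_k\to pv_0^{p-1}w$ in $X$, where $w$ is a nonzero element of the space \eqref{center}. The derivatives of these functions then converge in $Y$. Dividing \eqref{diff} by $d_k^2$ gives $\Omega(w,w')=0$. This is again a contradiction, since $w$ and $w'$ are independent elements of \eqref{center}.
\end{proof}

\begin{proposition}\label{periodic}
Let $v\in\cM\setminus\{0\}$. Either $v$ is periodic, or $\cH(v)=0$ and $u=|x|^{-\sigma}v(\log|x|)$ is bounded.
\end{proposition}

\begin{proof}
Consider the limits $v_*$ of sequences $v(\cdot+t_k)$ with $t_k\to-\infty$. All of them satisfy $\cH(v_*)=\cH(v)$. If some $v_*$ is nonconstant, Lemma \ref{rigid}(i) gives $v(\cdot+t_k+\tau_k)=v_*$ for all large $k$, with $\tau_k\to0$. Hence $v$ is periodic. If some $v_*$ equals $v_0$, then $v\equiv v_0$ by Lemma \ref{rigid}(ii).

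In the remaining case $v(t)\to0$ as $t\to-\infty$, and so $\cH(v)=0$. Let $\delta=\frac12\min\{\Lambda(0),\Lambda(\sigma/2)\}$. Then $v^p\le\delta v+Ce^{\sigma t/2}$ on $\R$, whence $v\le\delta\,G*v+C'e^{\sigma t/2}$. Iterating this inequality and using \eqref{symbol}, we get $v\le2C'e^{\sigma t/2}$. Thus $u\in L^{p+1}_{\rm loc}(\R^N)$, and Theorem \ref{bubble} applies.
\end{proof}

\subsection{Continuation of periodic solutions}
Let $C^1_T$ be the space of $T$-periodic $C^1$ functions. For positive $\varphi\in C^1_T$ and $\ell>0$ put
\[
F(\varphi,\ell):=\varphi-G^\ell*\varphi^p,\qquad G^\ell(t):=\ell\, G(\ell t).
\]
Then $F(\varphi,\ell)=0$ exactly when $\varphi(\cdot/\ell)$ solves \eqref{cyl}. In that case $\varphi(\cdot/\ell)\in\cM$ by Proposition \ref{spheres}. Since $tG'\in L^1$, the map $\ell\mapsto G^\ell$ is $C^1$ with values in $L^1$, so $F$ and $\partial_\varphi F$ are $C^1$. Convolution with an $L^1$ function is compact on $C^1_T$. Hence the full derivative $DF$ is Fredholm of index one.

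\begin{lemma}\label{continue}
Let $v\in\cM$ be nonconstant and $T$-periodic. There is a $C^1$ curve $(\varphi_\eps,\ell_\eps)$ of zeros of $F$, equal to $(v,1)$ at $\eps=0$, such that $v_\eps:=\varphi_\eps(\cdot/\ell_\eps)$ satisfies $\frac d{d\eps}\cH(v_\eps)\big|_{\eps=0}\neq0$. If $v$ is even, then $v_\eps$ can be taken even.
\end{lemma}

\begin{proof}
Put $V=pv^{p-1}$. If $DF(v,1)(\psi,m)=0$, then $w=\psi-m\,t\,v'$ solves $w=G*(Vw)$, and so $w\in\cE(V)$. The map $(\psi,m)\mapsto w$ is injective. Thus the kernel of $DF(v,1)$ has dimension at most two, and its range has codimension at most one.

Since $G$ is even,
\begin{equation}\label{orth}
\int_0^TF(\varphi,\ell)\,(\varphi^p)'\,dt=0\qquad\text{for all }(\varphi,\ell).
\end{equation}
Differentiating at $(v,1)$ shows that the range is orthogonal to $(v^p)'$, so it does not contain $v'$. Therefore the range is a complement of $\R v'$, and the kernel is mapped onto $\cE(V)$. By the implicit function theorem, the set $\{F\in\R v'\}$ is near $(v,1)$ a $C^1$ surface tangent to this kernel. By \eqref{orth}, $F$ vanishes on it.

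Take a curve on this surface whose tangent corresponds to some $w$ independent of $v'$. Then $(v_\eps-v)/\eps\to w$ and $(v_\eps^p-v^p)/\eps\to Vw$ pointwise. Both quotients are bounded by $C(1+|t|)$, so they converge in $Y$. By \eqref{diff}, the derivative of $\cH(v_\eps)$ at $0$ is $\Omega(w,v')\ne0$.

If $v$ is even, restrict $F$ to even functions. The kernel then embeds into the even part of $\cE(V)$, which has dimension at most one because $v'$ is odd. So $DF(v,1)$ is onto, and the zeros of $F$ form a curve. Its tangent gives an even $w\neq0$, and we conclude as before.
\end{proof}

\begin{proposition}\label{count}
Every nonconstant periodic $v\in\cM$ satisfies $0<\cH(v)<h_0$. For each $h\in(0,h_0)$, the set $\cM_h$ consists of exactly one orbit.
\end{proposition}

\begin{proof}
Let $h\notin\{0,h_0\}$. By Proposition \ref{periodic}, the compact set $\cM_h$ consists of nonconstant periodic orbits. By Lemma \ref{rigid}(i) each of them is open in $\cM_h$, so their number $n(h)$ is finite.

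We claim that $n$ is locally constant. For $h'$ close to $h$, Lemma \ref{continue} gives an orbit of $\cM_{h'}$ close to each orbit of $\cM_h$, so $n(h')\ge n(h)$. Suppose that $h_k\to h$ and $n(h_k)>n(h)$. Choose $n(h)+1$ elements of $\cM_{h_k}$ on distinct orbits and pass to convergent subsequences. The limits belong to $\cM_h$, so $n(h)\ge1$ and two of them lie on the same orbit. After a translation, this contradicts Lemma \ref{rigid}(i). The claim is proved.

Since $\cH$ is bounded on $\cM$, it follows that $n=0$ outside $[0,h_0]$. By Lemma \ref{continue}, the levels $0$ and $h_0$ then contain no nonconstant periodic solution either. This proves the first assertion, and it shows that $\cM_{h_0}=\{v_0\}$. It remains to find the constant value of $n$ on $(0,h_0)$.

Consider $F$ on even functions of period $T_0=2\pi/\xi_0$. We have $F(v_0,\ell)=0$ for all $\ell$, and $\partial_\varphi F(v_0,\ell)$ multiplies $\cos j\xi_0t$ by $1-p\Lambda(0)/\Lambda(ij\xi_0/\ell)$. At $\ell=1$ this factor vanishes only for $j=1$, and its derivative in $\ell$ is then nonzero. The theorem on bifurcation from a simple eigenvalue \cite{CR} gives nonconstant even zeros of $F$ that converge to $(v_0,1)$. Hence $n\ge1$.

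Suppose that $n\ge2$. Take $h_k\uparrow h_0$ and $v_k,\tilde v_k\in\cM_{h_k}$ on different orbits. By compactness both sequences tend to $v_0$. By Proposition \ref{plane}(ii) and \eqref{center}, the normalized differences from $v_0$ converge along a subsequence to nonzero sinusoids. After bounded translations we may therefore assume that $v_k(0)=\tilde v_k(0)=v_0$ and that
\[
\frac{v_k-v_0}{\eps_k}\to\sin\xi_0t,\qquad\frac{\tilde v_k-v_0}{\tilde\eps_k}\to\sin\xi_0t\qquad\text{in }X,
\]
for some $\eps_k,\tilde\eps_k>0$. Let $d_k=\|v_k-\tilde v_k\|_X$. In the same way, $(v_k-\tilde v_k)/d_k$ converges along a subsequence to a nonzero element of \eqref{center} that vanishes at $0$. This element is $c\sin\xi_0t$ with $c\neq0$. The remainder in \eqref{diff} is zero here, and so
\[
0=\Omega\Big(\frac{v_k-\tilde v_k}{d_k},\frac{v_k'+\tilde v_k'}{\eps_k+\tilde\eps_k}\Big)\longrightarrow c\,\xi_0\,\Omega(\sin\xi_0t,\cos\xi_0t)\neq0 .
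\]
This contradiction shows that $n=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Propositions \ref{spheres}, \ref{periodic} and \ref{count}, only the statement on the shape of $v$ remains to be proved.

Each factor in \eqref{product} is a completely monotone function of $\xi^2$, and hence so is the product. By Bernstein's theorem, $G$ is a positive mixture of heat kernels. The heat kernel on a circle decreases strictly with the distance. Therefore $G_T:=\sum_{j\in\mathbb Z}G(\cdot+jT)$ satisfies
\begin{equation}\label{positive}
G_T(t-\tau)-G_T(t+\tau)>0\qquad\text{for }t,\tau\in(0,T/2).
\end{equation}
Let $v\in\cM$ be positive, even and $T$-periodic, and put $V=pv^{p-1}$. The operator $\psi\mapsto V^{1/2}G*(V^{1/2}\psi)$ on odd $T$-periodic functions is compact and self-adjoint in $L^2(0,T/2)$. By \eqref{positive} its kernel is positive. So its largest eigenvalue $\nu_1$ is simple and has a positive eigenfunction. Let $\nu_2<\nu_1$ be the next eigenvalue. If $v$ is nonconstant, then $V^{1/2}v'$ is an eigenfunction with eigenvalue $1$. Hence $v'$ has one sign in $(0,T/2)$ if and only if $\nu_2<1$, and by \eqref{positive} the sign is then strict.

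Let $J$ be the set of $h\in(0,h_0)$ such that $\cM_h$ contains an even function which, for some $T>0$, is $T$-periodic and monotone in $(0,T/2)$. For $v_0$ and the period $T_0$ we have $\nu_2=\Lambda(i\xi_0)/\Lambda(2i\xi_0)<1$. The condition $\nu_2<1$ is stable under small changes of $(\varphi,\ell)$. So the solutions that bifurcate from $v_0$ show that $J\neq\emptyset$, and the even case of Lemma \ref{continue} shows that $J$ is open.

Now let $h_k\in J$ tend to $h\in(0,h_0)$, with corresponding solutions $v_k$ and periods $T_k$. Along a subsequence, $v_k\to v\in\cM_h$ and $T_k\to T\in[0,\infty]$. The function $v$ is periodic and nonconstant. This excludes $T=0$, which would make $v$ constant, and $T=\infty$, which would make it monotone on a half-line. Thus $h\in J$.

We conclude that $J=(0,h_0)$. Translating by $T/2$ if necessary, we obtain $v'<0$ in $(0,T/2)$, and then $T$ is the minimal period.
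\end{proof}

\section{Isolated singularities: proof of Theorem \ref{thm2}}\label{local}

Let $u$ be as in Theorem \ref{thm2}, and fix $\alpha$ with $0<4\alpha<\min\{1,\sigma\}$. We first reduce the problem to an approximate form of \eqref{cyl}.

\begin{lemma}\label{approx}
There is a function $v$, bounded in $C^2(\R)$ and with positive infimum, that satisfies \eqref{cone} and equals $e^{\sigma t}\bar u(e^t)$ for $t$ near $-\infty$. Moreover, $q:=v-G*v^p$ satisfies
\begin{equation}\label{error}
|q(t)|+|q'(t)|\le Ce^{2\alpha t}\qquad\text{for all }t\in\R .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{cjsx}, for small $\rho$ the functions $\rho^\sigma u(\rho\,\cdot)$ are bounded in $L^1_s$, and they lie between two positive constants on $B_4\setminus B_{1/4}$. The interior Schauder estimates for $\Ds$, see \cite[Section 2]{RS}, bound them in $C^2(B_2\setminus B_{1/2})$. Hence, on a half-line $\{t\le t_1\}$, the function $\bar v(t):=e^{\sigma t}\bar u(e^t)$ is bounded in $C^2$ and has a positive infimum.

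By Lemma \ref{classical}, $u-(-\Delta)^{-s}(u^p\mathbf 1_{B_{1/2}})$ is $s$-harmonic in $B_{1/2}$, so it is bounded near the origin. We average over spheres and use $u=\bar u\,(1+O(|x|))$ and \eqref{symbol}. This gives
\begin{equation}\label{averaged}
\bar v-G*(\bar v^p\mathbf 1_{\{t<t_1\}})=O(e^{4\alpha t})\qquad\text{as }t\to-\infty .
\end{equation}
Thus every $C^1_{\rm loc}$ limit of $\bar v(\cdot+t_k)$, with $t_k\to-\infty$, solves \eqref{cyl} and has a positive infimum. By Proposition \ref{spheres} and Lemma \ref{compact}, it satisfies \eqref{cone} strictly. It follows that $|\bar v'|\le\sigma\bar v$ on some half-line $\{t\le t_0\}$, with $t_0\le t_1$.

Put $v=\bar v\circ\vartheta$, where $\vartheta$ is smooth, $0\le\vartheta'\le1$, $\vartheta(t)=t$ for $t\le t_0-1$, and $\vartheta$ is constant for $t\ge t_0$. Then $v$ satisfies \eqref{cone}. By \eqref{averaged}, $|q|\le Ce^{4\alpha t}$. Since $q$ is bounded in $C^2(\R)$, \eqref{error} follows by interpolation.
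\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $v$ and $q$ be as in Lemma \ref{approx}, so that $v-q=G*v^p$. Put
\[
H(t):=\tfrac12\Omega_t(v-q,v'-q')+\tfrac sNv(t)^{p+1}.
\]
By \eqref{green}, $H'=\frac12\big((v^p)'q-v^pq'\big)$. So $H(t)=h+O(e^{2\alpha t})$ as $t\to-\infty$, for some $h$. Every limit of $v(\cdot+t_k)$ with $t_k\to-\infty$ belongs to $\cM_h$ and has a positive infimum. By Theorem \ref{thm1}, all these limits lie on one periodic orbit $\mathcal O$, which may be $\{v_0\}$. We claim that
\begin{equation}\label{distance}
\operatorname{dist}_X\big(v(\cdot+t),\mathcal O\big)=O(e^{\alpha t})\qquad\text{as }t\to-\infty .
\end{equation}

Suppose instead that the ratio of this distance to $e^{\alpha t}$ tends to infinity along a sequence $t_k\to-\infty$. Put $v_k=v(\cdot+t_k)$ and $q_k=q(\cdot+t_k)$. We may assume that $v_k\to v_*\in\mathcal O$ in $C^1_{\rm loc}$. If $v_*=v_0$, let $\tilde v_k=v_0$. Otherwise fix $t_*$ with $v_*'(t_*)\neq0$, and choose $\tilde v_k\in\mathcal O$ with $\tilde v_k\to v_*$ and $\tilde v_k(t_*)=v_k(t_*)$. In both cases $d_k:=\|v_k-\tilde v_k\|_X\to0$, and
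\[
\|q_k\|_X+|H(t_k)-h|\le Ce^{2\alpha t_k}=o(d_k^2).
\]

Let $V_k\in\cA$ be the potential \eqref{potential} of the pair $v_k,\tilde v_k$, and let $w_k=v_k-q_k-\tilde v_k$. Then $\cL w_k=V_k(w_k+q_k)$, so that
\[
w_k-S_{V_k}(V_kq_k)\in\cE(V_k).
\]
By Proposition \ref{plane}(ii), along a subsequence $w_k/d_k$ converges in $X$ to some nonzero $w\in\cE(pv_*^{p-1})$. The computation of Lemma \ref{difference} applies to $v_k-q_k$ and $\tilde v_k$, with an additional error $O(|q_k(0)|)$. It gives
\[
\tfrac12\Omega(w_k,\,v_k'-q_k'+\tilde v_k')=H(t_k)-h+O\big(d_k^3+|q_k(0)|\big)=o(d_k^2).
\]
If $v_*$ is nonconstant, we divide by $d_k$ and get $\Omega(w,v_*')=0$, while $w(t_*)=0$. If $v_*=v_0$, the second argument equals $w_k'$, and dividing by $d_k^2$ gives $\Omega(w,w')=0$. Both conclusions contradict Proposition \ref{plane}(iii). This proves \eqref{distance}.

Let $T$ be a period of the functions in $\mathcal O$. By \eqref{distance}, for each $j\in\mathbb N$ there is $\psi_j\in\mathcal O$ with $|v-\psi_j|\le Ce^{-\alpha j}$ on $[-j,-j+T+1]$. Two consecutive intervals overlap in a full period, so $\|\psi_{j+1}-\psi_j\|_{L^\infty(\R)}\le Ce^{-\alpha j}$. Hence $\psi_j$ converges uniformly to some $\psi\in\mathcal O$, and $v(t)-\psi(t)=O(e^{\alpha t})$ as $t\to-\infty$. By Theorem \ref{cjsx}, the function $u_*(x)=|x|^{-\sigma}\psi(\log|x|)$ has the required property.
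\end{proof}

\appendix
\section{An inequality for the symbol}\label{app}

We prove \eqref{popov} under the assumption \eqref{range}. Put $b=\frac12\min\{s,1\}$ and $\eta=\xi/2$. By \eqref{symbol},
\begin{equation}\label{quotient}
-\frac{\Lambda(\gamma+i\xi)}{s+i\xi}=\frac{4^s}{2}\,\frac{b+i\eta}{s/2+i\eta}\cdot
\frac{\Gamma(\sigma+s+b+i\eta)}{\Gamma(\sigma+b+i\eta)}\cdot\frac{\Gamma(s-b-i\eta)}{\Gamma(1-b-i\eta)} .
\end{equation}
We must show that this number has positive real part. This is clear for $\eta=0$, and by conjugation we may assume that $\eta>0$.

For $a>0$, the function
\[
\beta(a):=\frac{\partial}{\partial a}\arg\Gamma(a+i\eta)=\sum_{j\ge0}\frac{\eta}{(a+j)^2+\eta^2}
\]
is positive and decreasing. By the functional equation of $\Gamma$,
\[
A(a):=\int_a^{a+1}\beta=\arctan\frac\eta a\in\Big(0,\frac\pi2\Big).
\]
An argument of \eqref{quotient} is
\[
\Theta=A(b)-A(s/2)+\int_{\sigma+b}^{\sigma+s+b}\beta+\int_{s-b}^{1-b}\beta ,
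\]
and it suffices to show that $|\Theta|<\pi/2$.

Suppose that $s\le1$, so that $b=s/2$. Since $N\ge2$, we have $\sigma+b=(N-s)/2\ge1-s/2$. Therefore
\[
0<\Theta\le\int_{1-s/2}^{1+s/2}\beta+\int_{s/2}^{1-s/2}\beta=A(s/2)<\frac\pi2 .
\]

Suppose that $s>1$, so that $b=1/2$. Then
\[
\Theta=A(1/2)-A(s/2)+I,\qquad I:=\int_{\sigma+1/2}^{\sigma+s+1/2}\beta-\int_{1/2}^{s-1/2}\beta .
\]
Since $\beta$ is decreasing, $I\le A(s-1/2)\le A(s/2)$. Hence $\Theta\le A(1/2)<\pi/2$. On the other hand, \eqref{range} says that $m:=\min\{s-\frac12,\sigma+\frac12\}\le\frac32$. So
\[
I\ge-\int_{1/2}^m\beta\ge-A(1/2),
\]
and $\Theta\ge-A(s/2)>-\pi/2$. \qed

\end{document}
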